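\documentclass[11pt,oneside]{amsart}
\usepackage{amssymb,paralist}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem*{con}{Prest's Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Coker}{Coker}
\DeclareMathOperator{\mo}{mod}
\DeclareMathOperator{\add}{add}
\DeclareMathOperator{\KG}{KG}
\DeclareMathOperator{\Zg}{Zg}
\DeclareMathOperator{\en}{end}
\newcommand{\F}{\mathcal{F}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\Pj}{\mathcal{P}}
\newcommand{\Ov}{\mathcal{O}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\Zc}{\mathcal{Z}}

\begin{document}

\title{On the Krull--Gabriel dimension of non-domestic algebras}
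\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Prest conjectured that a finite-dimensional algebra over an algebraically closed field has finite Krull--Gabriel dimension if and only if it is domestic. We prove the ``only if'' part for all algebras, in the stronger form that the Krull--Gabriel dimension of a non-domestic algebra is undefined. The proof uses, for arbitrary tame algebras, an analogue of the description of bands by their Kronecker stretches, which Ricke used for the once-punctured torus. The ``if'' part remains open.
\end{abstract}

\subjclass[2020]{Primary 16G60; Secondary 16G70, 03C60}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
The Krull--Gabriel dimension was brought into representation theory by Geigle \cite{Ge1} in 1985. Let $A$ be a finite-dimensional algebra over an algebraically closed field $k$, and let $\F(A)$ be the abelian category of finitely presented functors $\mo(A)\to\mo(k)$. Factor out the objects of finite length and repeat this transfinitely. The \textit{Krull--Gabriel dimension} $\KG(A)$ is the first stage at which all objects have finite length. If there is no such stage, the dimension is \textit{undefined} and we write $\KG(A)=\infty$.

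The algebra $A$ is \textit{domestic} if a fixed finite set of one-parameter families of tubes contains almost all indecomposable modules of each dimension. The following is one of the main problems on $\KG(A)$, see \cite{Pr, Sc}.

\begin{con}
The dimension $\KG(A)$ is finite if and only if $A$ is domestic.
\end{con}

Wild algebras have $\KG(A)=\infty$, see \cite{Pr}, so the conjecture concerns tame algebras. It has been studied class by class: for tame hereditary and tubular algebras \cite{Ge1,Ge2}, string algebras \cite{Sc,LPP}, strongly simply connected algebras \cite{We}, cycle-finite algebras \cite{Sk}, standard self-injective algebras of polynomial growth \cite{Pa} and weighted surface algebras \cite{EJP}. These results rest on explicit knowledge of the algebras or their modules. Our main result settles one implication with no hypothesis on $A$.

\begin{theorem}\label{main}
If $A$ is not domestic, then $\KG(A)=\infty$.
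\end{theorem}

By a theorem of Ziegler \cite{Z} on countable rings, this has the following consequence.

\begin{corollary}
Over a countable algebraically closed field, every non-domestic algebra has $2^{\aleph_0}$ indecomposable pure-injective modules.
\end{corollary}

Parts of the proof have a parallel in Ricke's work \cite{Ri} on the Jacobian algebras of the once-punctured torus. She writes the relevant strings and bands as sequences of stretches $(x_2^-x_1)^{a_i}$ along a Kronecker subquiver and reads off morphisms by comparing the lengths $a_i$. The neighbours of a rigid string then arise by repeating its pattern more and more often, and each neighbour has neighbours of the same kind. This is the Farey recursion.

A general tame algebra has no strings, so no result of \cite{Ri} applies directly. However, each one-parameter family $M$ defines a functor to Kronecker modules, and we regard the summands of its value on $N$ as the stretches of $N$ along $M$. The role of neighbours is played by the following notion. A pair $(M,X)$ of families, possibly equal, is \textit{linked} if for general parameters $s,t$ some map $M_s\to X_t$ does not factor through $\add\{\tau^iDA\mid i\geq 0\}$. Each family determines a generic module, which is a point of the Ziegler spectrum $\Zg(A)$. Theorem \ref{main} follows from the next two results.

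\begin{theorem}\label{perfect}
Let $A$ be tame. The generic modules of the families occurring in linked pairs form a subset of $\Zg(A)$ without isolated points.
\end{theorem}

\begin{prop}\label{start}
Let $A$ be tame. If some generic module lies in the closure of the set of all other generic modules, then there is a linked pair of families.
\end{prop}

The closest earlier results are those of Schr\"oer \cite{Sc} for non-domestic string algebras and of Geigle \cite{Ge2} for tubular algebras. There the self-similarity comes from concatenating bands and from rational slopes, respectively. We rely on Crawley-Boevey's theory of tame algebras \cite{CB1,CB2,CB3}. Passing from tubes to generic modules is an idea of Krause \cite{Kr}, and counting modules together with a nilpotent endomorphism goes back to Kac \cite{Ka}.

Section 2 collects the background. Stretches are introduced in Section 3, and Section 4 constructs $\tau$-invariant extensions of linked modules. Theorem \ref{perfect} is proved in Section 5. Section 6 treats long regular stretches by degeneration, and Section 7 completes the proofs. In Section 8 we comment on the converse, which we do not prove.

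\section{Background}
We write $\hom(X,Y)=\dim\Hom(X,Y)$ and $\en(X)=\hom(X,X)$. The standard duality is $D$ and the Nakayama functor is $\nu$. A module $X$ is \textit{$\tau$-invariant} if $\tau X\cong X$. If $\sigma\colon P_1\to P_0$ is a projective presentation of $X$, then $\Ker\nu\sigma$ is the direct sum of $\tau X$ and an injective module, which is zero for minimal $\sigma$. For all $Z$ we have (see \cite{ARS})
\begin{equation}\label{AR}
\hom(X,Z)-\hom(Z,\Ker\nu\sigma)=\hom(P_0,Z)-\hom(P_1,Z).
\end{equation}

\subsection{The Ziegler spectrum}
We refer to \cite{Pr} for this subsection. The points of $\Zg(A)$ are the indecomposable pure-injective modules. The sets $\{H\mid F(H)\neq0\}$ with $F\in\F(A)$ form a basis of open sets. The space is quasi-compact, its finite-dimensional points are open, and its points of finite endolength are closed. A \textit{generic module} is an infinite-dimensional point of finite endolength.

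\begin{theorem}[see \cite{Z,Kr,Pr}]\label{zg}
If $\KG(A)\neq\infty$, then $A$ is not wild, every non-empty subset of $\Zg(A)$ has an isolated point, and every non-empty closed subset contains a point of finite endolength.
\end{theorem}

\subsection{One-parameter families}
From now on, until the proof of Theorem \ref{main}, the algebra $A$ is tame.

\begin{theorem}[\cite{CB1,CB2}]\label{cb}
For each generic module $G$ one can choose a ring $R=k[\lambda,h^{-1}]$ and an $A$-$R$-bimodule $M$, free of finite rank over $R$, with $M\otimes_Rk(\lambda)\cong G$, such that the following hold:
\begin{compactenum}[(i)]
\item $M\otimes_R-$ preserves indecomposability, non-isomorphism and Auslander--Reiten sequences.
\item For each $d$, almost all indecomposable modules of dimension $d$ have the form $M_t^{(j)}=M\otimes_RR/(\lambda-t)^j$, and finitely many $M$ suffice for this.
\end{compactenum}
Moreover, $A$ is domestic if and only if it has only finitely many generic modules.
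\end{theorem}

We fix such a choice, call the bimodules $M$ \textit{families}, and write $G_M=G$ and $M_t=M_t^{(1)}$. The zeros of $h$ and $\infty$ are the \textit{exceptional points} of $M$. For every other $t$ the modules $M_t^{(j)}$ form a homogeneous tube.

To handle general parameters, fix an algebraically closed field $\Omega\supset k$ of uncountable transcendence degree. A \textit{module} will be a finite-dimensional $A\otimes\Omega$-module. It is \textit{constant} if it is defined over $k$. A functor $F\in\F(A)$ extends to modules by using the same presentation. For $t$ transcendental over $k$ we have $F(M_t)\neq0$ if and only if $F(G_M)\neq0$. Elements of $\Omega$ are \textit{independent} if they are algebraically independent over $k$.

In each fixed dimension, (i) and (ii) are first-order statements about the field, so they persist over $\Omega$ with the same families. Hence every indecomposable module is either constant or of the form $M_t^{(j)}$ with $t$ transcendental.

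Let $\T$ be an Auslander--Reiten component which is a stable tube, and let $T_j$ be the direct sum of its modules of quasi-length $j$. A finitely presented functor over $\Omega$, of either variance, has a resolution by three representable functors. It \textit{avoids} $\T$ if the representing modules can be chosen without summands in $\T$. Every such functor avoids almost all tubes. If it is defined over a subfield $k'$ and $t$ is transcendental over $k'$, then it avoids the tube of $M_t$.

\begin{lemma}\label{tube}
Suppose that $F$ avoids $\T$.
\begin{compactenum}[(i)]
\item We have $\dim F(T_j)=j\dim F(T_1)$ for all $j$.
\item If $F$ is covariant and does not vanish on $\T$, then there is a family $X$ with $F(X_t)\neq0$ for almost all $t\in\Omega$.
\end{compactenum}
\end{lemma}
\begin{proof}
The functors $\Hom(Z,-)$ and $\Hom(-,Z)$ are exact on the sum of Auslander--Reiten sequences $0\to T_j\to T_{j-1}\oplus T_{j+1}\to T_j\to0$, unless $Z$ and $T_j$ have a common summand. This proves (i).

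It also shows that $\chi(F')=\lim_j\dim F'(T_j)/j$ is a non-negative integer for each finitely presented covariant $F'$. The function $\chi$ is additive on exact sequences. By \cite{CB3}, such a function is a finite sum of functions $F'\mapsto\operatorname{length}_{\End(G)}F'(G)$, with $G$ indecomposable of finite endolength. Since $\chi$ vanishes on simple functors, these $G$ are generic. As $\chi(F)>0$, one of them has $F(G)\neq0$. By Theorem \ref{cb} over $\Omega$, the functor $F$ is non-zero on infinitely many indecomposables of one dimension. So for some family $X$ and some $j$ it is non-zero on infinitely many $X_t^{(j)}$. Now (ii) follows from (i), because $\dim F(X_t)$ is a constructible function of $t$.
\end{proof}

If $X\neq M$ and $t$ is transcendental, then $X_t$ is not of the form $M_s^{(j)}$. Indeed, $s$ would be transcendental, and by (i) the same functors would vanish on the distinct closed points $G_X$ and $G_M$.

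\subsection{Lattices}
Let $\Ov=\Omega[[\varepsilon]]$. A \textit{lattice} is an $A\otimes\Ov$-module $\Y$ which is free of finite rank over $\Ov$. It has a \textit{special fibre} $\Y_0=\Y/\varepsilon\Y$ and a \textit{general fibre} $\Y_\eta=\Y[\varepsilon^{-1}]$. Dimensions of Hom-spaces can only go up on passing from general to special fibres. For lattices $\Y,\Y'$, reduction modulo $\varepsilon$ gives an injection
\begin{equation}\label{red}
\Ext^1(\Y',\Y)/\varepsilon\Ext^1(\Y',\Y)\hookrightarrow\Ext^1(\Y'_0,\Y_0).
\end{equation}
We write $\mo(A,d)$ for the variety of module structures on a $d$-dimensional space. The orbit of $Y$ in it has dimension $d^2-\en(Y)$.

\section{Kronecker stretches}
The indecomposable Kronecker modules are the preprojective modules $Q_n$, the preinjective modules $I_n$ and the regular modules $R_s^{(n)}$ with \textit{eigenvalue} $s\in\mathbb{P}^1$. Their dimensions are $2n+1$, $2n+1$ and $2n$. We call $n$ the \textit{size} and put $R_s=R_s^{(1)}$. Recall that $\hom(R_s,I_n)=\hom(Q_n,R_s)=1$, and that $\Hom(I_m,I_n)=0=\Hom(Q_n,Q_m)$ for $m<n$.

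Fix a family $M$. Choose a finitely generated $A\otimes k[\lambda]$-submodule $L$ of $M$ with $L[h^{-1}]=M$. After adding further generators of the form $\lambda^ig$, it has a presentation
\[\sigma(\lambda)=\sigma_0+\lambda\sigma_1\colon P_1[\lambda]\longrightarrow P_0[\lambda]\]
with projective $A$-modules $P_0,P_1$. For a module $N$, the maps $\sigma_0,\sigma_1$ define a Kronecker module
\[K(N)=\big(\Hom(P_0,N)\rightrightarrows\Hom(P_1,N)\big).\]
Its indecomposable summands are the \textit{stretches} of $N$ along $M$.

The functor $K$ is exact, so it has a left adjoint $\Phi$ and a right adjoint $\Psi$. All three are defined over $k$. On $\Omega[\lambda]$-modules, viewed as Kronecker modules, $\Phi$ is $L\otimes_{k[\lambda]}-$. For non-exceptional $s$ we therefore have $\Phi(R_s^{(j)})=M_s^{(j)}$. Moreover, $\Psi(R_s)=\Ker\nu\sigma(s)$ is the direct sum of $M_s$ and an injective module.

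\begin{lemma}\label{basic}
Let $s\in\Omega$ be non-exceptional and let $N$ be a module.
\begin{compactenum}[(i)]
\item The multiplicity of $R_s^{(j)}$ as a summand of $K(N)$ equals that of $M_s^{(j)}$ in $N$.
\item A map $g\colon M_s\to N$ is a split monomorphism if and only if its adjoint $R_s\to K(N)$ is one.
\item If the adjoint of $g$ lands in a sum of preinjective stretches of size at most $n$, then $g$ factors through $\add\Phi(I_0\oplus\dots\oplus I_n)$.
\item For each constant $Z$ there is an $n$ with the following property. If $s$ is transcendental and $N$ has a preinjective (resp.\ preprojective) stretch of size greater than $n$, then some map $M_s\to N$ (resp.\ $N\to M_s$) does not factor through $\add Z$.
\end{compactenum}
\end{lemma}
\begin{proof}
Put $h_j=\hom(M_s^{(j)},N)=\hom(R_s^{(j)},K(N))$. Both multiplicities in (i) equal $2h_j-h_{j-1}-h_{j+1}$. Part (ii) holds because $\Phi$ sends the left almost split map $R_s\to R_s^{(2)}$ to the left almost split map $M_s\to M_s^{(2)}$. Part (iii) is adjunction.

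For (iv) let $n$ bound the sizes of all stretches of $Z\oplus DA$. Their eigenvalues differ from $s$. So for $m>n$, no non-zero map $R_s\to I_m$ or $Q_m\to R_s$ factors through $\add K(Z\oplus DA)$. If $I_m$ (resp.\ $Q_m$) is a stretch of $N$, adjunction gives a map $M_s\to N$ (resp.\ $N\to\Psi(R_s)$) which does not factor through $\add(Z\oplus DA)$. In the second case take its component $N\to M_s$.
\end{proof}

A long preinjective stretch behaves like a direct summand, up to a bounded error.

\begin{lemma}\label{split}
There are constants $c$ and $c_F$, for $F\in\F(A)$, with the following property. Suppose that $I_n$ is a stretch of $N$, and let $U=M_{s_1}\oplus\dots\oplus M_{s_n}$ with distinct non-exceptional $s_j$. Then there is a map $a\colon U\to N$ with
\[\dim\Ker F(a)\leq c_F\qquad\text{and}\qquad\dim\Coker\Hom(a,A)\leq c.\]
\end{lemma}
\begin{proof}
Put $B=\bigoplus_jR_{s_j}$. There is an exact sequence $0\to B\to I_n\to I_0\to0$. Let $a\colon U=\Phi(B)\to N$ be adjoint to $B\to I_n\to K(N)$, and let $b\colon N\to\Psi(I_n)$ be adjoint to a projection $K(N)\to I_n$. Then $ba$ is adjoint to a map $q\colon K(U)\to I_n$.

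By Lemma \ref{basic}(ii) the unit $B\to K(U)$ splits, say $K(U)=B\oplus J$, and $q|_B$ is the inclusion. The indecomposable summands of $J$ have bounded dimension, and by Lemma \ref{basic}(i) their eigenvalues are exceptional. So $J\in\add J_0$ for a Kronecker module $J_0$ depending only on $M$.

The cokernel of $\Hom(J_0,B)\to\Hom(J_0,I_n)$ has dimension at most $c_0=\hom(J_0,I_0)$. Choose $c_0$ maps spanning it. Together with the inclusion of $B$ they give a map
\[r\colon B'=B\oplus J_0^{c_0}\longrightarrow I_n\]
through which all maps $J\to I_n$ factor. Hence $q=rq'$, where $q'$ is the identity on $B$. Let $a'\colon U\to\Psi(B')$ be adjoint to $q'$. Then $ba=\Psi(r)a'$.

The map $R_{s_j}\to K\Psi(B')$ adjoint to $a'|_{M_{s_j}}$ is a split monomorphism, since its composite with the counit is $q'|_{R_{s_j}}$. So each $a'|_{M_{s_j}}$ is a split monomorphism. The $M_{s_j}$ are pairwise non-isomorphic, so $a'$ is one as well.

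Since $\Psi$ is left exact, $\Psi(B)\to\Psi(I_n)$ is injective and its cokernel embeds in $\Psi(I_0)$. Thus the kernel and cokernel of $\Psi(r)$ have bounded dimension. The long exact sequences give the same for $\Hom(Z,\Psi(r))$ and $\Hom(\Psi(r),Z)$, with bounds depending on $Z$. A presentation of $F$ then gives the same for $F(\Psi(r))$. Both claims now follow from $ba=\Psi(r)a'$.
\end{proof}

\begin{definition}
The family $M$ is \textit{right unbounded} if for each constant $Z$ there are a family $X$ and a map $M_s\to X_t$, with $s,t$ independent, which does not factor through $\add Z$. \textit{Left unbounded} is defined dually, using maps $X_t\to M_s$.
\end{definition}

By Lemma \ref{basic}, $M$ is right unbounded if and only if the modules $X_t$, with $X$ any family and $t$ transcendental, have preinjective stretches of unbounded size.

\section{Linked modules}
Let $\I_m$ (resp.\ $\Pj_m$) be the ideal of maps factoring through $\add\{\tau^iDA\mid0\leq i<m\}$ (resp.\ $\add\{\tau^{-i}A\mid0\leq i<m\}$). Put $\I=\bigcup_m\I_m$ and $\Pj=\bigcup_m\Pj_m$.

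\begin{lemma}\label{ideal}
Let $X$ and $Y$ be $\tau$-invariant.
\begin{compactenum}[(i)]
\item We have $\I(X,Y)=\Pj(X,Y)$.
\item If $\Pj_1(X,Y)\subseteq\I_m(X,Y)$, then $\I(X,Y)=\I_m(X,Y)$.
\end{compactenum}
\end{lemma}
\begin{proof}
The translate $\tau$ is an equivalence from modules modulo projectives to modules modulo injectives. It therefore induces isomorphisms
\[\Hom(X,Y)/(\Pj_{l+1}+\I_m)\cong\Hom(\tau X,\tau Y)/(\Pj_l+\I_{m+1}).\]
So the dimension of $(\Pj_l+\I_m)(X,Y)$ depends only on $l+m$. It is constant for large $l+m$, which gives (i). Under the hypothesis of (ii) we get $\dim\I_{m'+1}(X,Y)=\dim\I_{m'}(X,Y)$ for all $m'\geq m$.
\end{proof}

A pair $(X,Y)$ of $\tau$-invariant modules is \textit{linked} if $\Hom(X,Y)\neq\I(X,Y)$. A pair $(M,X)$ of families is linked if $(M_s,X_t)$ is linked for independent $s,t$. By (i) these notions are self-dual.

A class $\xi\in\Ext^1(Y,X)$ is \textit{essential} if the corresponding sequence stays exact under $\Hom(-,\tau^iDA)$ for all $i\geq0$. Under the Auslander--Reiten formula $\Ext^1(Y,X)\cong D\overline{\Hom}(X,\tau Y)$, exactness under $\Hom(-,Z)$ means that $\xi$ vanishes on all maps through $\add Z$. So the essential classes form a subspace $V(Y,X)$, which is non-zero exactly when $(X,Y)$ is linked. By Lemma \ref{ideal}(i), essential sequences are also exact under $\Hom(-,A)$.

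Let $0\to X\to E\to Y\to0$ be essential with class $\xi$. Minimal presentations of $X$ and $Y$ combine to a presentation
\[\sigma_E=\begin{pmatrix}\sigma_X&\zeta\\0&\sigma_Y\end{pmatrix}\]
of $E$. Put $E'=\Ker\nu\sigma_E$. Since $\nu X\to\nu E$ is injective, the snake lemma gives an exact sequence $0\to\tau X\to E'\to\tau Y\to0$. Call its class $\xi'$.

\begin{lemma}\label{prime}
The rule $\xi\mapsto\xi'$ is an injective linear map $V(Y,X)\to V(\tau Y,\tau X)$.
\end{lemma}
\begin{proof}
Apply \eqref{AR} first to $\sigma_X,\sigma_Y,\sigma_E$ and then to a minimal presentation of $Z$. This gives
\begin{align*}
\hom(X\oplus Y,Z)-\hom(E,Z)&=\hom(Z,\tau X\oplus\tau Y)-\hom(Z,E')\\
&=\hom(\tau X\oplus\tau Y,\tau Z)-\hom(E',\tau Z).
\end{align*}
Hence $\xi'$ is essential, and $\xi'=0$ if and only if $\xi=0$. Both $\xi$ and $\xi'$ depend linearly on $\zeta$, so the rule is well defined and linear.
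\end{proof}

Now let $(X,Y)$ be linked and fix an isomorphism $\tau Y\cong Y$. An isomorphism $\tau X\cong X$ turns $\xi\mapsto\xi'$ into an automorphism of $V(Y,X)$. It has an eigenvector $\xi$. After rescaling the isomorphism $\tau X\cong X$ we have $\xi'=\xi$, and we call such a non-zero class \textit{fixed}.

\begin{corollary}\label{fixed}
Let $\xi_j\in V(Y,X_j)$, for $1\leq j\leq l$, be fixed classes with respect to one isomorphism $\tau Y\cong Y$. Then the middle term $E$ of $(\xi_j)\in\Ext^1(Y,\bigoplus_jX_j)$ is the direct sum of $\tau E$ and an injective module. Each indecomposable summand of $E$ is $\tau$-periodic or belongs to a finite set depending only on $A$.
\end{corollary}
\begin{proof}
We have $(\xi_j)'=(\xi_j')$, so $E\cong E'$. Hence the set of indecomposable summands of $E$ is closed under $\tau$ and $\tau^{-1}$. A finite $\tau$-orbit which is not periodic contains a projective module.
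\end{proof}

\section{The neighbours of a family}
In this section all stretches are taken along $M$.

\begin{prop}\label{near}
Let $M$ be right unbounded and let $F\in\F(A)$ with $F(G_M)\neq0$. Then there is a family $X\neq M$ such that $F(G_X)\neq0$ and $(M,X)$ is linked.
\end{prop}
\begin{proof}
Choose $X$ such that $X_t$, for $t$ transcendental, has a stretch $I_n$ with $n$ large. Then $X\neq M$ for reasons of dimension. Let $t,s_1,\dots,s_n$ be independent, and take $a\colon U\to X_t$ as in Lemma \ref{split}. Since $\dim F(U)\geq n>c_F$, we have $F(X_t)\neq0$.

Let $s,t$ be independent. There are two cases, and which one occurs does not depend on $X$.

Case 1: $\Hom(M_s,A)\neq\I(M_s,A)$. Then $\I(U,A)$ has codimension at least $n>c$ in $\Hom(U,A)$. So some map $U\to A$ outside $\I$ factors through $a$. Hence some component $M_{s_j}\to X_t$ of $a$ is not in $\I$.

Case 2: $\Hom(M_s,A)=\I_m(M_s,A)$ for some $m$. Then $\Pj_1(M_s,X_t)\subseteq\I_m(M_s,X_t)$, so $\I(M_s,X_t)=\I_m(M_s,X_t)$ by Lemma \ref{ideal}(ii). The number $m$ depends only on $M$. For large $n$, Lemma \ref{basic}(iv) gives a map $M_s\to X_t$ outside $\I_m$.
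\end{proof}

For the opposite direction we attach many members of $M$ to one module. This corresponds to repeating a pattern in a string.

\begin{prop}\label{repeat}
Let $Y$ be a $\tau$-invariant module defined over an algebraically closed subfield $k'$ of finite transcendence degree over $k$. Suppose that $(M_t,Y)$ is linked for $t$ transcendental over $k'$. Then $M$ is right unbounded.
\end{prop}
\begin{proof}
Fix an isomorphism $\tau Y\cong Y$ over $k'$, and a fixed class in $V(Y,M_t)$ defined over $\overline{k'(t)}$. Let $s,t_1,t_2,\dots$ be algebraically independent over $k'$. Transport the class along isomorphisms $\overline{k'(t)}\cong\overline{k'(t_j)}$ to get fixed classes $\xi_j\in V(Y,M_{t_j})$. For each $l$, the class $\xi=(\xi_1,\dots,\xi_l)$ gives a sequence
\[0\longrightarrow U=\bigoplus_{j=1}^lM_{t_j}\overset{i}{\longrightarrow}E_l\longrightarrow Y\longrightarrow0.\]
Every permutation of the pairs $(t_j,\xi_j)$ is induced by an automorphism of $\Omega$ over $k'$.

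Step 1: The largest size of a preinjective stretch of $E_l$ tends to infinity.

Suppose that one inclusion $M_{t_j}\to E_l$ splits. Then $\xi_j=\sum_{m\neq j}g_{jm}\xi_m$ with maps $g_{jm}\colon M_{t_m}\to M_{t_j}$. By symmetry this holds for all $j$. So $\xi=g\xi$ with $g$ in the radical of $\End(U)$, which forces $\xi=0$. Hence no such inclusion splits.

Again by symmetry, $E_l$ has no summand $M_{t_j}^{(m)}$ with $m\geq2$ once $\dim U>\dim Y$. By Lemma \ref{basic}(i) and (ii), the adjoint of each inclusion therefore lands in the sum of the preinjective stretches. Suppose that these have size at most $n$. Then $i$ factors through $\add Z$, where $Z=\Phi(I_0\oplus\dots\oplus I_n)$.

The subspace $\Hom(Z,U)$ of $\Hom(Z,E_l)$ has codimension at most $p=\hom(Z,Y)$. So $i=ig+g'$, where $g\in\End(U)$ factors through $\add Z$ and $g'$ factors through $Z^p$. As $Z$ is constant, $g$ lies in the radical. Thus $g'=i(1-g)$ is injective and $\dim U\leq p\dim Z$. This bounds $l$ in terms of $n$.

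Step 2: The number of long stretches is bounded.

Let $n_0$ bound the sizes of the stretches of the $M_{t_j}$. Call a preinjective stretch \textit{long} if its size exceeds $n_0$, and \textit{short} otherwise. A map $R_s\to K(U)$ lands in short stretches, and so does its composite with $K(i)$. Hence the number of long stretches of $E_l$ is at most
\[\hom(M_s,E_l)-\hom(M_s,U)\leq\hom(M_s,Y)=:C.\]

Step 3: We pass from $E_l$ to a family.

Let $N_l$ be an indecomposable summand of $E_l$ having a preinjective stretch of the largest size. By Step 1 and Corollary \ref{fixed}, $N_l$ is $\tau$-periodic for large $l$. By \cite{HPR}, its component in the stable Auslander--Reiten quiver is finite or a tube. We claim that each stable component contains $N_l$ for only finitely many $l$.

This is clear for finite components, so consider a tube of rank $r$. Only finitely many of its $\tau$-orbits have non-stable neighbours, since such an orbit contains a neighbour of a projective or injective module. On all other meshes the dimension is additive. So the differences of dimensions along arrows of the tube are bounded, and so are the dimensions of the kernels of irreducible maps. If $N_l$ lies in the tube, a cycle of $2r$ irreducible maps gives a nilpotent endomorphism $f$ of $N_l$ with $\dim\Ker K(f)\leq C'$. Here $C'$ depends only on the tube.

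The sum of all preinjective stretches and the sum of the short ones are both invariant under $K(f)$. Let $B$ be the quotient of the first by the second. By Step 2 we have $\hom(R_\mu,B)\leq C$ for all $\mu$, so $K(f)^C$ kills these spaces. The images of the $R_\mu$ generate $B$, so $K(f)^C$ kills $B$. A subquotient killed by an operator has dimension at most that of its kernel. Thus $\dim B\leq CC'$, and Step 1 proves the claim.

Let $Z$ be any constant module. Let $F$ be the quotient of $\Hom(M_s,-)$ by the maps through $\add Z$; it is finitely presented over $\Omega$. Almost all periodic stable components contain no neighbour of a projective or injective module, and so are full Auslander--Reiten components. By the claim, for large $l$ the module $N_l$ lies in a component which is a stable tube avoided by $F$. Also $F(N_l)\neq0$ by Lemma \ref{basic}(iv). Lemma \ref{tube}(ii) now gives a family $X$ with $F(X_t)\neq0$ for almost all $t$, as required.
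\end{proof}

\begin{proof}[Proof of Theorem \ref{perfect}]
Let $(M,X')$ be linked. By Proposition \ref{repeat} the family $M$ is right unbounded. By Proposition \ref{near}, every neighbourhood of $G_M$ contains some $G_X\neq G_M$ with $(M,X)$ linked.

For the second member of a linked pair, apply this over $A^{\mathrm{op}}$. This is possible because linkedness is self-dual, and because $N\mapsto DF(DN)$ lies in $\F(A^{\mathrm{op}})$ for each $F\in\F(A)$.
\end{proof}

\section{Long regular stretches}
In this section $M$ is a family with an exceptional point $\lambda_0$. We assume that the modules $X_t$, with $X\neq M$ and $t$ transcendental, have stretches $R_{\lambda_0}^{(n)}$ of unbounded size. Our aim is to find a linked pair. For string algebras, the construction amounts to making a long stretch of a band one period longer.

Let $u$ be a local coordinate at $\lambda_0$. We use curve selection in the following form. Suppose that $(Y,\lambda_0)$ lies in the closure of a constructible subset $S$ of $\mo(A,d)\times(\mathbb{P}^1\setminus\{\lambda_0\})$. Then there are a finite extension $\Ov=\Omega[[\varepsilon]]$ of $\Omega[[u]]$ and a lattice $\Y$ with $\Y_0=Y$, such that $(\Y_\eta,\lambda)$ is a point of $S$. Here $\lambda$ is the point with coordinate $u$. Finitely many such lattices can be defined over one ring $\Ov$, which we enlarge when necessary.

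For a family $X\neq M$ put $d=\dim X_t+\dim M_\lambda$. Let $\Zc_X\subseteq\mo(A,d)\times\mathbb{P}^1$ be the closure of the set of pairs $(Y,\lambda)$ with $Y\cong X_t\oplus M_\lambda$, where $t$ and $\lambda$ are non-exceptional.

\begin{lemma}\label{absorb}
For some family $X\neq M$ there is a point $(Y,\lambda_0)\in\Zc_X$ with
\[Y\cong\bigoplus_{i=1}^r(C_i)_{c_i}^{(j_i)},\]
where the $C_i$ are families and $c_1,\dots,c_r$ are independent.
\end{lemma}
\begin{proof}
Consider the closure of the set of pairs $(N,\lambda)$ with $N\cong M_\lambda$. Call the modules in its fibre over $\lambda_0$ the \textit{limits} of $M$. Reducing any lattice in $M\otimes\Omega((u))$ shows that limits exist. Let $N_1,\dots,N_m$ be generic points over $k$ of the irreducible components of this fibre. Choose lattices $\mathcal{N}_a$ with special fibres $N_a$ and common general fibre $M_\lambda$.

Step 1: We find a degeneration with few endomorphisms.

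Write the pencil $\sigma$ near $\lambda_0$ as $\sigma'+u\sigma''$, and let $\mathcal{L}$ be its cokernel over $\Ov$. Then $\mathcal{L}[\varepsilon^{-1}]\cong M_\lambda$. So for some $c$, multiplication by $\varepsilon^c$ on $\mathcal{L}$ factors through each $\mathcal{N}_a$. Choose $X\neq M$ such that $X_t$ has a stretch $R_{\lambda_0}^{(n)}$ with $n>c$. We take $t$ transcendental over a field of definition of the $N_a$.

The cokernel of $\Hom(\sigma'+u\sigma'',X_t\otimes\Ov)$ has a summand $\Ov/u^n$. This cokernel contains $\Ext^1(\mathcal{L},X_t\otimes\Ov)$ with torsion-free quotient. So this Ext-group has a torsion element not killed by $\varepsilon^c$. Hence each $\Ext^1(\mathcal{N}_a,X_t\otimes\Ov)$ has non-zero torsion.

Choose $a$ such that $e_0=\en(X_t\oplus N_a)$ is minimal. By semicontinuity,
\begin{equation}\label{min}
\en(Y_1\oplus Y_2)\geq e_0
\end{equation}
whenever $Y_1$ is in the closure of the union of the orbits of the members of $X$, and $Y_2$ is a limit of $M$. Take a torsion class in $\Ext^1(\mathcal{N}_a,X_t\otimes\Ov)$ which is not divisible by $\varepsilon$. Its middle term is a lattice with general fibre $X_t\oplus M_\lambda$. By \eqref{red}, its special fibre $E$ is a non-split extension of $N_a$ by $X_t$. Therefore $(E,\lambda_0)\in\Zc_X$ and $\en(E)<e_0$.

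Step 2: We count modules together with an endomorphism.

Let $(Y^*,\lambda^*)$ be a generic point of $\Zc_X$ over $k$, so that $Y^*\cong X_{t^*}\oplus M_{\lambda^*}$. Put $e=\en(Y^*)$. Then $\dim\Zc_X=d^2-e+2$. The endomorphisms of $Y^*$ whose component on $X_{t^*}$ is nilpotent form a hyperplane. Let $f^*$ be a generic point of it, and let $b^*$ be the eigenvalue of the component of $f^*$ on $M_{\lambda^*}$.

Let $W$ be the closure over $k$ of the point $(Y^*,\lambda^*,f^*,b^*)$. It is irreducible of dimension $d^2+1$. At each of its points $(Y,\lambda,f,b)$, the map $f$ is an endomorphism of $Y$ with characteristic polynomial
\[x^{\dim X_{t^*}}(x-b)^{\dim M_{\lambda^*}}.\]
As $W$ is stable under scaling $(f,b)$, it contains $(E,\lambda_0,0,0)$. Choose an irreducible component through this point of the fibre of $W$ over $\lambda_0$. It has dimension $d^2$. Let $(Y,\lambda_0,f,b)$ be a generic point of it. Then $\en(Y)\leq\en(E)<e_0$.

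On the open subset $b\neq0$ of $W$, the two generalised eigenspaces form vector bundles of submodules. At the generic point of $W$ they are $X_{t^*}$ and $M_{\lambda^*}$. So every module over this open subset has the form $Y_1\oplus Y_2$ in \eqref{min}. Our point therefore has $b=0$, and $f$ is nilpotent.

Let $r$ be the number of indecomposable summands of $Y$, counted with multiplicity. Let $p\leq r$ be the transcendence degree of the parameters of the non-constant ones. The point $Y$ has transcendence degree at most $d^2-\en(Y)+p$ over $k$. The nilpotent elements of $\End(Y)$ form a variety of dimension $\en(Y)-r$. Adding these gives $d^2\leq d^2+p-r$. Hence $p=r$, which is the assertion.
\end{proof}

\begin{lemma}\label{jump}
If both fibres of a lattice $\Y$ are $\tau$-invariant, then $\hom(\Y_0,\tau^iDA)=\hom(\Y_\eta,\tau^iDA)$ for all $i\geq0$.
\end{lemma}
\begin{proof}
For constant $Z$ put
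\[\delta(Z)=\hom(\Y_0,Z)-\hom(\Y_\eta,Z),\qquad\delta'(Z)=\hom(Z,\Y_0)-\hom(Z,\Y_\eta).\]
The fibres have the same dimension vector. So $\delta(DA)=\delta'(A)=0$, and \eqref{AR} for a minimal presentation of $Z$ gives $\delta'(Z)=\delta(\tau Z)$.

A minimal presentation of $\Y_0$ lifts to a presentation of $\Y$. Its general fibre is the direct sum of a minimal presentation of $\Y_\eta$, an isomorphism, and a map $P\to0$. Applying \eqref{AR} to both fibres gives $\delta(Z)-\delta'(Z)=-\hom(P,Z)$. Since $\delta(A)\geq0$, we get $P=0$. Thus $\delta(\tau Z)=\delta(Z)$ for all $Z$, and the claim follows from $\delta(DA)=0$.
\end{proof}

\begin{prop}\label{regular}
Under the assumption of this section, some family is right unbounded.
\end{prop}
\begin{proof}
Take $X$ and $Y$ as in Lemma \ref{absorb}. Define $Y'$ like $Y$, with parameters $c_i'$ such that all $c_i,c_i'$ are independent. Then $(Y',\lambda_0)\in\Zc_X$ as well. Choose lattices $\Y$ and $\Y'$ with special fibres $Y$ and $Y'$, and with general fibres $X_t\oplus M_\lambda$ and $X_{t'}\oplus M_\lambda$ for the same $\lambda$.

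The Auslander--Reiten sequence of the common summand $M_\lambda$ gives a non-zero class in $\Ext^1(\Y'_\eta,\Y_\eta)$. It is essential, because $M_\lambda$ is not constant. Some non-zero multiple of it comes from a class in $\Ext^1(\Y',\Y)$ which is not divisible by $\varepsilon$. Let $\mathcal{E}$ be the middle term of this class. By \eqref{red} the sequence $0\to Y\to\mathcal{E}_0\to Y'\to0$ does not split. For $Z=\tau^iDA$, Lemma \ref{jump} gives
\[\hom(\mathcal{E}_0,Z)\geq\hom(\mathcal{E}_\eta,Z)=\hom(\Y_\eta\oplus\Y'_\eta,Z)=\hom(Y\oplus Y',Z).\]
So the sequence is essential, and $(Y,Y')$ is linked.

Hence $(C_c^{(j)},Y')$ is linked for some summand $C_c^{(j)}$ of $Y$. The functors $\Hom(-,Y')/\I_m$ are finitely presented and defined over $k(c_1',\dots,c_r')$, so they avoid the tube of $C_c$. By Lemma \ref{tube}(i) none of them vanishes on $C_c$. Thus $(C_c,Y')$ is linked, and $C$ is right unbounded by Proposition \ref{repeat}.
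\end{proof}

\section{The Krull--Gabriel dimension is undefined}
\begin{proof}[Proof of Proposition \ref{start}]
Suppose that $G_M$ lies in the closure of $\{G_X\mid X\neq M\}$. Consider the stretches along $M$ of all $X_t$, with $X\neq M$ and $t$ transcendental. By Lemma \ref{basic}(i) and the remark after Lemma \ref{tube}, their eigenvalues are exceptional.

Assume that their sizes are bounded. Then they form a finite set; let $B$ be their direct sum. Take $n$ larger than all these sizes, and let $F_0$ be the quotient of $\Hom(Q_n,-)$ by the maps through $\add B$. Then $F_0(B)=0$, while $F_0(R_s)\neq0$ for transcendental $s$. By adjunction $F=F_0\circ K$ lies in $\F(A)$. It vanishes on all $G_X$ with $X\neq M$ but not on $G_M$, a contradiction.

So there are stretches of unbounded size. As $M$ has only finitely many exceptional points, we may assume that they are all preinjective, all preprojective, or all regular with one eigenvalue. By Lemma \ref{basic}(iv) or Proposition \ref{regular}, some family is right or left unbounded. Proposition \ref{near} or its dual, applied to the forgetful functor, gives a linked pair.
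\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose that $A$ is not domestic and $\KG(A)\neq\infty$. By Theorem \ref{zg} and Drozd's dichotomy (see \cite{CB1}), $A$ is tame. By Theorem \ref{cb} there are pairwise non-isomorphic generic modules $G_1,G_2,\dots$. The closed set
\[\bigcap_{n\geq1}\overline{\{G_i\mid i\geq n\}}\]
is non-empty by quasi-compactness. It contains no finite-dimensional point, since these are open. By Theorem \ref{zg} it contains a generic module, so Proposition \ref{start} gives a linked pair. The set in Theorem \ref{perfect} is then non-empty and has no isolated point. This contradicts Theorem \ref{zg}.
\end{proof}

\section{The converse}
A finite set of closed points is discrete. So Theorem \ref{perfect} also restricts the structure of domestic algebras.

\begin{corollary}
Let $A$ be domestic, let $M$ and $X$ be families, and let $s,t$ be independent. Then every map $M_s\to X_t$ factors through $\add\{\tau^iDA\mid i\geq0\}$. If $A$ is also self-injective, then $\Ext^1(X_t,M_s)=0$.
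\end{corollary}

We do not prove that domestic algebras have finite Krull--Gabriel dimension. Our arguments use $\tau$-invariance throughout, and they say little about the modules outside the tubes. For string algebras those modules account for the value of $\KG(A)$, see \cite{LPP}. By Theorem \ref{main}, this implication is all that remains of Prest's Conjecture. A proof of it would also show that $\KG(A)$ is never an infinite ordinal.

\end{document}
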